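\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{st}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{num}{}[section]
\newcommand{\rmap}{\longrightarrow}
\newcommand{\F}{\mathcal{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Pontryagin classes of leaf spaces and the sharpness of Bott's vanishing theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Bott \cite{Bott} proved that, for a foliation $\F$ of codimension $q$ on a manifold $M$, all real polynomials in the Pontryagin classes of the normal bundle vanish in degrees $>2q$. Crainic and Moerdijk \cite[Theorem 2]{CM} constructed these classes in the \v Cech--De Rham cohomology $\check H^*(M/\F)$ of the leaf space, and showed that the vanishing already takes place there. It remains to decide whether there are any other universal relations. In terms of the Haefliger groupoid $\Gamma^q$, the question is whether the map
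\begin{equation}\label{nu}
H^*(BO(q);\R)\rmap H^*(B\Gamma^q;\R)\cong\check H^*(\Gamma^q)
\end{equation}
is injective in degrees $\leq 2q$.

A positive answer would follow from the conjecture of Haefliger and Thurston that the homotopy fiber of $B\Gamma^q\rmap BO(q)$ is $2q$-connected (see \cite{Nar}). Thurston \cite{Thu} proved that this fiber is $(q+1)$-connected, so that (\ref{nu}) is injective in degrees $\leq q+2$. To our knowledge this range has not been improved. Some classes of higher degree are detected on products of the examples given by Thurston's theorem. Lawson \cite{Law} observed in this way that $p_1^k\neq0$ in codimension $2k$. Hurder \cite[Section 2]{Hur} proved that the monomials $p_{m_1}\cdots p_{m_r}$ with $\sum(4m_i-2)\leq q$ are linearly independent. In degree $2q$ his list consists of at most one class.

In this paper we show that (\ref{nu}) is injective in all degrees $\leq 12q/7$, and that Bott's relations are the only ones when $q=4,5,7,9,11$ (Corollary \ref{range}). For $q\leq3$ this follows from Thurston's theorem. Both statements come from Theorem \ref{main}, which lowers the codimension needed for a generator of degree $4m$ from $4m-2$ to $2m+1$, and to $2m$ when $m\leq 2$. No value below $2m$ is possible. We do not reach the range $2q$ in every codimension; the first case left open is a single possible relation of degree $12$ in codimension $6$.

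The proof does not use Thurston's theorem. We begin with families of flat $SL_2(\R)$-bundles for which a high power of the Euler class is non-zero (Section \ref{flat}). We turn this Euler class into the Euler class of a summand of a normal bundle, at the cost of two more transverse dimensions (Section \ref{discs}). A reflection argument in group homology then removes one parameter from the three-parameter family (Section \ref{reflections}). In the last section we give an application to diffeomorphism groups, and state the homological assertion which would give the range $2q$ in general.

\section{The kernel of the characteristic map}\label{kernel}

Foliations are smooth, and cohomology has real coefficients unless others are indicated.

\begin{num}\label{char}{\bf The characteristic map. }\rm Let $c_i(A)=Tr(A^i)$, $A\in\mathfrak{gl}_q$. For a foliation $(M,\F)$ with normal bundle $\nu$, the transversal Chern--Weil construction of \cite{CM} gives an algebra map
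\[ k_\F:\R[c_1,\ldots,c_q]\rmap\check H^*(M/\F), \]
which factors through $\check H^*(\Gamma^q)$. Its composition with the pull-back $\pi^*:\check H^*(M/\F)\rmap H^*(M)$ is the ordinary Chern--Weil map of $\nu$. The map $k_\F$ kills the $c_i$ with $i$ odd, and it vanishes in cohomological degrees $>2q$.

The class $\pi^*k_\F(c_{2m})$ is a non-zero constant times $s_m(\nu)$, where $s_m$ is the $m$-th Newton polynomial in the Pontryagin classes. The class $s_m$ has degree $4m$ and is additive on direct sums. For an oriented plane bundle with Euler class $x$ it equals $x^{2m}$. For a partition $\lambda=(\lambda_1,\ldots,\lambda_r)$ we write
\[ |\lambda|=\textstyle\sum\lambda_i,\qquad s_\lambda=s_{\lambda_1}\cdots s_{\lambda_r},\qquad c_{2\lambda}=c_{2\lambda_1}\cdots c_{2\lambda_r}. \]
If $2k\leq q$, the $s_\lambda$ with $|\lambda|=k$ form a basis of $H^{4k}(BO(q))$.
\end{num}

\begin{num}{\bf Other transversal bundles. }\rm The vanishing theorem of \cite{CM} applies to every transversal principal bundle. If the bundle may be chosen freely and its group $K$ is compact, sharpness is elementary. Take on $(T^2)^q$ the product of $q$ irrational linear foliations, and the tensor product $L$ of line bundles of degree one pulled back from the factors. The product connection is flat along the leaves, which are simply connected, so $L$ is transversal. Moreover $c_1(L)^q\neq0$. A non-zero invariant polynomial for $K$ is non-zero on the generator of some circle subgroup. If its degree is at most $q$, it therefore gives a non-zero class on the $K$-bundle induced from $L$. The difficulty in (\ref{nu}) is that the bundle has to be the normal bundle.
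\end{num}

\begin{num}\label{haef}{\bf Haefliger structures. }\rm We use the definition by cocycles \cite{Hae}, and allow the local maps to take values in arbitrary $q$-manifolds. Haefliger structures have normal bundles, and they can be pulled back and multiplied. Multiplying by a constant map to $\R$ raises the codimension by one and adds a trivial line to the normal bundle. Any structure on a finite polyhedron is the pull-back of a foliation $(M,\F)$ along a continuous map. For this one extends the structure, by a retraction, to an open neighborhood in a Euclidean space, and takes its foliated microbundle \cite{Hae}.
\end{num}

We can now state the main result. Put
\[ q(\lambda)=2|\lambda|+\#\{i:\lambda_i\geq3\}. \]

\begin{st}\label{main} For every $q$ there is a transversally oriented foliation $(M,\F)$ of codimension $q$ for which the classes
\[ k_\F(c_{2\lambda})\in\check H^*(M/\F),\qquad q(\lambda)\leq q, \]
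are linearly independent, and remain so in $H^*(M)$. In particular, the classes $s_\lambda$ with $q(\lambda)\leq q$ are linearly independent in $H^*(B\Gamma^q)$.
\end{st}

A partition of $k$ has at most $\lfloor k/3\rfloor$ parts $\geq3$. Together with the vanishing theorem, this gives:

\begin{cor}\label{range}\begin{enumerate}[(i)]
\item The map {\rm(\ref{nu})} is injective in degree $4k$ whenever $2k+\lfloor k/3\rfloor\leq q$. In particular it is injective in all degrees $\leq 12q/7$.
\item If $q\leq5$ or $q=7,9,11$, the kernel of {\rm(\ref{nu})} consists exactly of the classes of degree $>2q$.
\item If $q=2k$, the image of {\rm(\ref{nu})} in degree $2q$ has dimension at least $\lfloor k/2\rfloor+1$.
\end{enumerate}
\end{cor}

For instance, $p_1^2$ and $p_2$ are independent in codimension $4$. The theorem is deduced from its special case for partitions with one part, which is proved in Sections \ref{flat}--\ref{reflections}.

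\begin{prop}\label{onepart} For every $m\geq1$ there is a space $E_m$ with a transversally oriented Haefliger structure for which $s_m(\nu)\neq0$, of codimension $2m$ if $m\leq2$ and of codimension $2m+1$ if $m\geq3$.
\end{prop}

{\it Proof of Theorem \ref{main}:} We use the triangularity argument familiar from Pontryagin numbers \cite[\S16]{MS}. Choose $z_m\in H_{4m}(E_m)$ with $\langle s_m,z_m\rangle\neq0$. After pulling back, we may assume that $E_m$ is a finite polyhedron. For $\lambda=(\lambda_1,\ldots,\lambda_r)$ with $q(\lambda)\leq q$, give $E_\lambda=\prod E_{\lambda_i}$ the product structure, with its codimension raised to $q$. Put $z_\lambda=z_{\lambda_1}\times\cdots\times z_{\lambda_r}$. For $\mu=(\mu_1,\ldots,\mu_t)$, additivity gives
\[ \langle s_\mu,z_\lambda\rangle=\sum_{\alpha}\ \prod_{i=1}^r\Big\langle\prod_{\alpha(l)=i}s_{\mu_l}\,,\ z_{\lambda_i}\Big\rangle, \]
where $\alpha$ runs over the maps $\{1,\ldots,t\}\rmap\{1,\ldots,r\}$ such that $\sum_{\alpha(l)=i}\mu_l=\lambda_i$ for all $i$. If $t\leq r$, such a map exists only when $\mu=\lambda$. In that case every term equals $\prod\langle s_{\lambda_i},z_{\lambda_i}\rangle\neq0$.

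Given a non-trivial combination $\sum a_\mu s_\mu$ of monomials with $q(\mu)\leq q$, choose $\lambda$ with $a_\lambda\neq0$ and with as many parts as possible. The combination is then non-zero on $z_\lambda$. Hence these monomials are independent on the disjoint union of the finitely many $E_\lambda$. By \ref{haef} they are independent on some foliated manifold $M$, and the theorem follows from \ref{char}. \ \ $\Box$

\section{Families of flat bundles}\label{flat}

From now on $G=SL_2(\R)$, and $\rho(t)\in G$ is the rotation through the angle $2\pi t$. For a principal $G$-bundle $P$ over $X$, we write $u\in H^2(X)$ for the Euler class of $P\times_G\R^2$.

\begin{num}{\bf Flatness along a map. }\rm Let $B$ be a manifold and $\varphi:X\rmap B$ a continuous map. We say that $P$ is {\it flat along $\varphi$} if it is equipped with local trivializations whose transition functions are locally of the form $\gamma_{ab}\circ\varphi$. Here the $\gamma_{ab}$ are smooth maps from open subsets of $B$ to $G$, and their germs are required to form a cocycle. One should think of a family of flat bundles on the fibers of $\varphi$, with parameter space $B$.
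\end{num}

\begin{num}\label{milnor}{\bf No parameters. }\rm If $B$ is a point, $P$ is just a flat bundle. By Milnor \cite{Mil}, a closed surface of genus two carries a flat $G$-bundle with $u\neq0$.
\end{num}

\begin{num}\label{spheres}{\bf Products of spheres. }\rm Let $T^j=\R^j/\Z^j$. We regard $\Sigma_j=(S^2)^j$ as the quotient of $[-1,1]^j\times T^j$ in which the $i$-th circle is collapsed over the two faces $x_i=\pm1$. Let $f=(f_1,\ldots,f_j)$ be smooth functions on $\R^j$ such that
\begin{equation}\label{faces}
f_i=0\mbox{ near the face }x_i=-1,\qquad f_i=1\mbox{ near the face }x_i=1.
\end{equation}
The quotient of $[-1,1]^j\times\R^j\times G$ by the relations
\[ (x,\theta+n,g)\sim(x,\theta,\rho(n\cdot f(x))g),\qquad n\in\Z^j, \]
is a $G$-bundle over $[-1,1]^j\times T^j$. Local lifts of $T^j$ to $\R^j$ trivialize it, and the transition functions are the $\rho(n\cdot f(x))$. Near the faces $x_i=\pm1$ we have $\rho(f_i)=1$, so there the trivializations do not depend on the lift of the $i$-th circle. The bundle therefore descends to a bundle $P_f$ over $\Sigma_j$, which is flat along the projection $x:\Sigma_j\rmap\R^j$.
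\end{num}

\begin{lem}\label{power} The Euler class of $P_f$ satisfies $u^j\neq0$.
\end{lem}

{\it Proof:} Condition (\ref{faces}) is convex, so $u$ does not depend on $f$. We may thus assume that $f_i$ is a function of $x_i$ alone. Then $P_f$ comes from a tensor product of circle bundles, pulled back from the $j$ factors. For $j=1$, the formula $(x,\theta)\mapsto(x,\theta,\rho(-\theta f(x)))$ defines a section away from the poles. It extends over one pole and winds once around the other, so the Euler number is $\pm1$. Hence $\langle u^j,[\Sigma_j]\rangle=\pm j!$. \ \ $\Box$

\section{From Euler classes to normal bundles}\label{discs}

To obtain a normal bundle, we form the bundle associated to $P$ whose fiber is made of two discs. The rotation group turns these discs at different speeds, and for this reason their contributions do not cancel.

We need to make an action trivial in the direction normal to the boundary. This is a known device for gluing actions (see \cite{Par}); we give the formula, since we need smoothness in the group variable.

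\begin{lem}\label{collar} Let $G$ act smoothly on a closed disc $D$. The surface $N=D\cup(\partial D\times(-\infty,0])$, obtained by attaching a collar, has a smooth structure extending that of the interior of $D$ and that of the open collar, for which the action extended by $g(\theta,s)=(g\theta,s)$ is smooth.
\end{lem}

{\it Proof:} Choose coordinates $(\theta,t)\in\partial D\times[0,1)$ near the boundary of $D$. For small $t$, locally uniformly in $g$, we have $g(\theta,t)=(a,te^{b})$, with $a$ and $b$ smooth in $(g,\theta,t)$. Define $s>0$ by $t=\exp(-\exp(1/s))$, and use $(\theta,s)$ as coordinates on both sides of $\partial D$. For $s>0$ the action is
\[ g(\theta,s)=\Big(a,\ \frac{s}{1+s\log(1-b\,e^{-1/s})}\Big). \]
The functions $t(s)$ and $e^{-1/s}$ extend smoothly by zero to $s\leq0$. The formula then defines a smooth map, which equals $(g\theta,s)$ for $s\leq0$. \ \ $\Box$

\begin{num}\label{fiber}{\bf The fiber. }\rm Let $D_1$ be the space of rays in $\R^2\times[0,\infty)$, with $G$ acting linearly on $\R^2$. Its boundary is the circle $S$ of rays in $\R^2$. Let $D_2$ be the closed hyperbolic disc, with boundary $\R P^1$. Let $N_1,N_2$ be the surfaces given by Lemma \ref{collar}, and let $\kappa:S\rmap\R P^1$ be the equivariant double covering. Orient the discs so that $\rho(t)$ turns both in the positive direction. Then $\rho(t)$ turns $D_1$ through the angle $2\pi t$ and $D_2$ through the angle $4\pi t$, and $\kappa$ has degree $2$. Define the $G$-space
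\[ Y=D_1\cup(S\times[0,1])\cup D_2, \]
where $S\times0$ is attached to $\partial D_1$ by the identity and $S\times1$ to $\partial D_2$ by $\kappa$. It has the homology of a $2$-sphere. The group $H_2(Y)$ is generated by a cycle $[Y]$ in which $D_1$ and $D_2$ have multiplicities $1$ and $-2$.

There are equivariant maps $\varphi_1:Y-D_2\rmap N_1$ and $\varphi_2:Y-D_1\rmap N_2$. They are the identity on the discs, and on the open cylinder they are given by
\[ \varphi_1(\theta,t)=(\theta,-t(1-t)),\qquad\varphi_2(\theta,t)=(\kappa\theta,-t(1-t)). \]
On the overlap $\varphi_2=(\kappa\times id)\circ\varphi_1$, and $\kappa\times id$ is an equivariant, orientation preserving local diffeomorphism between the open collars. Thus $Y$ carries an invariant Haefliger structure of codimension $2$. Its normal bundle $\tau$ is an oriented $G$-equivariant plane bundle. It restricts to the tangent bundle on each disc, and over the cylinder it has a nowhere zero section $-\partial/\partial s$, which points out of both discs.
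\end{num}

\begin{prop}\label{transfer} Let $B$ be an oriented, stably parallelizable manifold of dimension $p$. Let $P$ be a $G$-bundle over a finite complex $X$, flat along $\varphi:X\rmap B$, with $u^{2m-1}\neq0$. Then $E=P\times_GY$ carries a transversally oriented Haefliger structure of codimension $p+2$ with $s_m(\nu)\neq0$.
\end{prop}

{\it Proof:} In the given trivializations of $P$, consider the maps $\varphi\times\varphi_i$ with values in $B\times N_i$. They are related by the local diffeomorphisms $(b,y)\mapsto(b,\gamma(b)y)$, where $\gamma$ is a transition germ of $P$, composed when necessary with $\kappa\times id$ or a local inverse of it. These germs form a cocycle because $\kappa\times id$ is equivariant. So we have a Haefliger structure of codimension $p+2$. Its normal bundle is the sum of the pull-back of $TB$ and the plane bundle $P\times_G\tau$. If $x$ denotes the Euler class of the latter, then $s_m(\nu)=x^{2m}$.

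Let $\pi:E\rmap X$ be the projection and $E^{(i)}=P\times_GD_i$. Let $U_i\in H^2(E)$ be the Thom class of the disc bundle $E^{(i)}$, extended by zero. The section $-\partial/\partial s$ lifts $x$ to
\[ H^2(E^{(1)},\partial E^{(1)})\oplus H^2(E^{(2)},\partial E^{(2)}). \]
Since an outward vector field along the boundary of a disc has index one, $x=U_1+U_2$.

Reduce the structure group of $P$ to $SO(2)$. Then $E^{(i)}$ retracts onto the section formed by the centers of the discs. By the speeds of rotation found in \ref{fiber}, $x$ restricts to $\pi^*u$ on $E^{(1)}$ and to $2\pi^*u$ on $E^{(2)}$. The product of $U_i$ with a class depends only on the restriction of that class to $E^{(i)}$. Therefore
\[ x^{2m}=U_1\cdot\pi^*u^{2m-1}+U_2\cdot\pi^*(2u)^{2m-1}. \]
The fiber is a homology $2$-sphere and $G$ is connected, so integration over $[Y]$ is a well-defined $H^*(X)$-linear map $\pi_!:H^*(E)\rmap H^{*-2}(X)$. We have $\pi_!U_1=1$ and $\pi_!U_2=-2$. Hence
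\[ \pi_!(x^{2m})=(1-4^m)\,u^{2m-1}\neq0.\ \ \Box \]

Applying this to \ref{milnor} proves Proposition \ref{onepart} for $m=1$. Applying it to Lemma \ref{power}, with $j=2m-1$ and $B=\R^j$, gives $s_m\neq0$ in codimension $2m+1$ for every $m$. Only the case $m=2$ is left, for which we need $u^3\neq0$ with two parameters instead of three.

\section{Removing a parameter}\label{reflections}

\begin{num}\label{torus}{\bf Torus classes. }\rm For $j\geq3$, let $\Lambda_j=C^\infty(S^{j-1},G)$, regarded as a discrete group. Functions $f_1,\ldots,f_j\in C^\infty(S^{j-1})$ determine a homomorphism $\Z^j\rmap\Lambda_j$, $n\mapsto\rho(n\cdot f)$. We denote the image of the fundamental class of $\Z^j$ by
\[ [f_1,\ldots,f_j]\in H_j(\Lambda_j;\Q). \]
The homomorphism factors through the additive group $A=C^\infty(S^{j-1})$, and $H_j(A;\Q)=\bigwedge^j_\Q A$. The class is the image of $f_1\wedge\cdots\wedge f_j$, so it is $\Q$-multilinear in the $f_i$.
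\end{num}

\begin{prop}\label{surgery} Suppose that $j\geq3$ and that all classes $[f_1,\ldots,f_j]$ vanish. Then there is a $G$-bundle over a finite complex $X$, flat along a map $X\rmap S^{j-1}$, with $u^j\neq0$.
\end{prop}

{\it Proof:} Choose a smooth function $\chi$ on $\R$, equal to $0$ on $(-\infty,-1/j]$ and to $1$ on $[1/j,\infty)$. Choose smooth functions $f_i$ on $\R^j$ with
\[ f_i(x)=\chi(x_i/|x|)\qquad\mbox{for }|x|\geq1/4. \]
On the faces $x_i=\pm1$ of the cube we have $|x_i|/|x|\geq1/\sqrt j>1/j$, so (\ref{faces}) holds. Let $D$ be the ball $|x|\leq1/2$, and write
\[ \Sigma_j=\Sigma'\cup(D\times T^j), \]
where $\Sigma'$ is the part on which $|x|\geq1/2$. Over $\Sigma'$ the transition functions of $P_f$ depend only on $x/|x|$. Hence $P_f|_{\Sigma'}$ is flat along the map $x/|x|$ to $S^{j-1}$. On a collar of the boundary $\partial D\times T^j$, it is pulled back from that boundary. On the boundary itself, which we identify with $S^{j-1}\times T^j$, it is given by the homomorphism $\Z^j\rmap\Lambda_j$ of the functions $f_i|_{S^{j-1}}$.

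By hypothesis, the corresponding map $T^j\rmap B\Lambda_j$ kills the rational fundamental class. It therefore does so already as a map into a finite connected subcomplex of $B\Lambda_j$. Let $W$ be the mapping cylinder of this map, so that $T^j\subset W$ has a collar. Let $w$ be a rational chain in $W$ with $\partial w=[T^j]$. If $\tilde W\rmap W$ is the induced $\Lambda_j$-covering, then $(S^{j-1}\times\tilde W\times G)/\Lambda_j$ is a $G$-bundle over $S^{j-1}\times W$. It is flat along the first projection, and it agrees with $P_f$ over $S^{j-1}\times T^j$. Gluing along the collars, we get a bundle over
\[ X=\Sigma'\cup_{\partial D\times T^j}(\partial D\times W) \]
which is flat along a map to $S^{j-1}$.

To compute $u^j$, we place both $X$ and $\Sigma_j$ inside
\[ Z=\Sigma_j\cup_{D\times T^j}(D\times W). \]
The bundles on $X$ and $\Sigma_j$ agree on $X\cap\Sigma_j=\Sigma'$, so they define a class $u\in H^2(X\cup\Sigma_j)$. By excision and the K\"unneth formula,
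\[ H^3(Z,X\cup\Sigma_j)=H^3\big((D,\partial D)\times(W,T^j)\big)=H^{3-j}(W,T^j)=0. \]
Thus $u$ extends to $Z$. The chain $D\times w$ is a homology in $Z$ between $[\Sigma_j]$ and a cycle $[\Sigma']\pm\partial D\times w$ contained in $X$. By Lemma \ref{power}, $u^j$ is non-zero on this cycle. \ \ $\Box$

\medskip
We now verify the hypothesis for $j=3$. The reason it holds is that any four points of the projective line have an orientation reversing symmetry. The lemma below is an analogue, for a ring of functions, of Hutchinson's theorem that conjugation by a matrix of determinant $-1$ acts trivially on $H_3(SL_2(A);\Z[\frac12])$ for local rings $A$ with sufficiently large residue field \cite[Corollary 5.5]{Hut}. The use of configurations in the projective line is standard in that subject. Our ring is not local, and we give a direct proof which requires no acyclicity statement.

\begin{lem}\label{mirror} For all $f_1,f_2,f_3\in C^\infty(S^2)$ we have $[f_1,f_2,f_3]=0$ in $H_3(\Lambda_3;\Q)$.
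\end{lem}

{\it Proof:} Let $\Lambda$ be the group of smooth maps from $S^2$ to the real $2\times2$ matrices of determinant $\pm1$. It contains $\Lambda_3$ with index two. Let $\Q^\epsilon$ denote $\Q$ with $\Lambda$ acting through the determinant. Then $H_3(\Lambda;\Q^\epsilon)$ is the $(-1)$-eigenspace of conjugation by $r={\rm diag}(1,-1)$ on $H_3(\Lambda_3;\Q)$, and the natural map is the projection onto this eigenspace. Since $r\rho(t)r^{-1}=\rho(-t)$, the class $[f_1,f_2,f_3]$ lies in the eigenspace. It is therefore enough to show that its image in $H_3(\Lambda;\Q^\epsilon)$ vanishes. By multilinearity we may assume that $0<f_i<1/6$, since such functions span $A=C^\infty(S^2)$ over $\Q$.

Let $K$ be the simplicial complex whose vertices are the smooth maps $S^2\rmap\R P^1$. A finite set of vertices is a simplex if their values are distinct at every point of $S^2$. The group $\Lambda$ acts on $K$. Give $\R^3$ the standard $\Z^3$-invariant triangulation, in which any two vertices of a simplex differ, up to sign, by a non-zero vector with entries $0$ and $1$. Send the vertex $n\in\Z^3$ to $\rho(n\cdot f)[1:0]$. Every non-empty partial sum of the $f_i$ lies in $(0,1/2)$, so this defines a $\Z^3$-equivariant simplicial map $\R^3\rmap K$. Consequently $H_3(\Z^3;\Q)\rmap H_3(\Lambda;\Q^\epsilon)$ factors through the equivariant homology group $H_3^\Lambda(K;\Q^\epsilon)$.

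We claim that this group is zero. There is a spectral sequence \cite[VII.7]{Bro}
\[ E^1_{a,b}=\bigoplus_\sigma H_b(\Lambda_\sigma;\Q^\epsilon\otimes\Q_\sigma)\Longrightarrow H^\Lambda_{a+b}(K;\Q^\epsilon). \]
Here $\sigma$ runs over representatives of the orbits of $a$-simplices, $\Lambda_\sigma$ is the stabilizer, and $\Q_\sigma$ is the orientation module of $\sigma$. We show that the four terms with $a+b=3$ vanish. Let $\Delta\subset\Lambda$ be the abelian subgroup of maps into the diagonal matrices. Recall that the homology of an abelian group with coefficients in a vector space is zero if some element acts by a scalar different from $1$.

\begin{enumerate}[(i)]
\item {\it Vertices.} Since $S^2$ is simply connected, any vertex can be rotated to the constant map $[1:0]$. Its stabilizer is the upper triangular group $A\rtimes\Delta$. On $\bigwedge^l_\Q A\otimes\Q^\epsilon$, the element ${\rm diag}(2,1/2)$ acts by $4^l$, and for $l=0$ the element $r$ acts by $-1$. Hence $H_*(\Delta;\bigwedge^l_\Q A\otimes\Q^\epsilon)=0$ for all $l$, and the Hochschild--Serre spectral sequence gives $E^1_{0,b}=0$.

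\item {\it Edges.} If one vertex is $[1:0]$, the other has the form $[h:1]$ with $h\in A$, and a unipotent element moves it to $[0:1]$. The stabilizer of this edge contains $\Delta$ with index two, and $\Delta$ acts trivially on $\Q_\sigma$. Since $H_*(\Delta;\Q^\epsilon)=0$, we get $E^1_{1,b}=0$.

\item {\it Triangles.} An element fixing three vertices of a simplex equals $\pm1$ at each point of $S^2$, and so is constant. The stabilizers are thus finite, and $E^1_{2,1}=0$.

\item {\it Tetrahedra.} The cyclic order of the four vertices is the same at all points of $S^2$. Label them $v_0,v_1,v_2,v_3$ in this order. At each point there is a unique projective transformation taking $(v_0,v_1,v_2)$ to $(v_1,v_0,v_3)$. It takes $v_3$ to $v_2$, because the cross-ratio is invariant under double transpositions. It also reverses the cyclic order. These transformations form a smooth map $S^2\rmap PGL_2(\R)$, which lifts to an element of $\Lambda$ of determinant $-1$. This element permutes the vertices evenly, so it acts by $-1$ on $\Q^\epsilon\otimes\Q_\sigma$. Hence $E^1_{3,0}=0$.
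\end{enumerate}
This proves the claim and the lemma. \ \ $\Box$

\medskip
By Lemma \ref{mirror} and Proposition \ref{surgery}, there is a bundle with $u^3\neq0$ which is flat along a map to $S^2$. Proposition \ref{transfer} turns it into a Haefliger structure of codimension $4$ with $s_2(\nu)\neq0$. This completes the proof of Proposition \ref{onepart}, and hence of Theorem \ref{main}.

\section{Relations to the Haefliger--Thurston conjecture}

Let $\Gamma^q_+$ be the groupoid of orientation preserving germs, and let $\overline{B\Gamma}{}^q$ be the homotopy fiber of $B\Gamma^q_+\rmap BSO(q)$.

\begin{num}{\bf Flat bundles over $3$-manifolds. }\rm Nariman \cite{Nar} proved that, for a closed manifold $M$ of dimension $q\not\equiv1\pmod4$, the map
\begin{equation}\label{diff}
H_3(B{\rm Diff}_0(M)^\delta;\Q)\rmap H_3(B{\rm Diff}_0(M);\Q)
\end{equation}
is surjective. He pointed out that the condition on $q$ can be dropped once one knows that the transgression
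\begin{equation}\label{transg}
H_{q+3}(BSO(q);\Q)\rmap H_{q+2}(\overline{B\Gamma}{}^q;\Q)
\end{equation}
vanishes for $q\equiv1\pmod 4$. This is one degree beyond the range of Thurston's theorem.
\end{num}

\begin{cor} The map {\rm(\ref{transg})} is zero for $q\equiv1\pmod4$. Hence, by \cite{Nar}, the map {\rm(\ref{diff})} is surjective in every dimension.
\end{cor}

{\it Proof:} For $q=1$ the source of (\ref{transg}) is zero. Otherwise $q=4k-3$ with $k\geq2$, and $2k+\lfloor k/3\rfloor\leq q$. Since $q$ is odd, $H^*(BSO(q))$ is generated by the Pontryagin classes. The foliation of Theorem \ref{main} is transversally oriented, so $H_{4k}(B\Gamma^q_+;\Q)\rmap H_{4k}(BSO(q);\Q)$ is surjective. The transgression vanishes on the image of this map. \ \ $\Box$

\begin{num}{\bf The remaining range. }\rm Suppose that the classes $[f_1,\ldots,f_j]$ of \ref{torus} vanish for $j=2m-1$. Then Propositions \ref{surgery} and \ref{transfer} give $s_m\neq0$ in codimension $2m$. If this holds for all odd $j$, the proof of Theorem \ref{main} shows that (\ref{nu}) is injective in degrees $\leq2q$ for every $q$, as the Haefliger--Thurston conjecture predicts. We do not know whether these classes vanish for any odd $j\geq5$. They still lie in the $(-1)$-eigenspace of conjugation by $r$. However, the proof of Lemma \ref{mirror} does not extend, because five or more general points of the projective line have no symmetry.
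\end{num}

\end{document}
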